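# Groups of Bredon cohomological dimension one, and Kropholler's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group of Bredon cohomological dimension one, with respect to any family of subgroups, has a tree as its classifying space. We also prove Kropholler's 1988 conjecture on almost invariant sets, and the Stallings–Swan–Dunwoody theorem for all totally disconnected locally compact groups. All three results follow from a version of the Dicks–Dunwoody Almost Stability Theorem in which the stabilisers need not be finite.

## 1. Introduction

A *family* is a non-empty set $\mathcal F$ of subgroups of a group $G$, closed under conjugation and under taking subgroups. Let $\operatorname{gd}_{\mathcal F}G$ be the least dimension of a model for $E_{\mathcal F}G$, and let $\operatorname{cd}_{\mathcal F}G$ be the Bredon cohomological dimension. Lück and Meintrup [LM] proved that
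$$\operatorname{cd}_{\mathcal F}G\le \operatorname{gd}_{\mathcal F}G\le\max\{3,\operatorname{cd}_{\mathcal F}G\}.$$

Fluch [F] asked whether $\operatorname{cd}_{\mathcal F}G=1$ implies $\operatorname{gd}_{\mathcal F}G=1$ for the family of virtually cyclic subgroups. He proved this for countable torsion-free soluble groups. The implication is conjectured for all groups and all families [GMP, §1]. It was known in the following cases:

- the trivial family (Stallings [St], Swan [Sw]);
- the family of finite subgroups (Dunwoody [Du1]);
- the virtually cyclic subgroups of a countable group (Degrijse [De]);
- families omitting some finite subgroup, where dimension one cannot occur (Grant–Meir–Patchkoria [GMP]);
- certain families arising from simple complexes of groups (Petrosyan–Prytuła [PP]).

We prove the conjecture.

**Theorem A.** *For every group $G$ and every family $\mathcal F$, we have $\operatorname{cd}_{\mathcal F}G\le1$ if and only if $\operatorname{gd}_{\mathcal F}G\le 1$.*

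Each dimension is zero exactly when $G\in\mathcal F$ [F]. Hence the two dimensions always agree, unless $\operatorname{cd}_{\mathcal F}G=2$ and $\operatorname{gd}_{\mathcal F}G=3$. That exception does occur [BLN].

For the second result, let $H\le G$. A subset of $G$ is *$H$-finite* if it lies in finitely many cosets $Hg$. A subset $A$ is *$H$-almost invariant* if $A\triangle Ag$ is $H$-finite for every $g\in G$. It is *proper* if neither $A$ nor $G\setminus A$ is $H$-finite.

**Theorem B (Kropholler's conjecture).** *Suppose $G$ has a proper $H$-almost invariant subset $A$ with $AH=A$. Then $G$ acts on a tree with no fixed vertex, so that $H$ is a vertex stabiliser and every edge stabiliser has a finite-index subgroup conjugate into $H$. If $G$ is generated by $H$ and finitely many elements, then $G$ splits non-trivially over a subgroup commensurable with a subgroup of $H$.*

For $H=1$ and $G$ finitely generated, this is Stallings' ends theorem. Special cases are due to Kropholler [K], Dunwoody–Roller [DR], Niblo [N], Kar–Niblo [KN] and Petrosyan [P]. Hagen and Touikan [HT] treated the case where the action on the dual cube complex is cocompact. Two announced proofs of the conjecture turned out to be incorrect; see [Du2].

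**Theorem C.** *A totally disconnected locally compact group has rational discrete cohomological dimension at most one if and only if it acts on a tree with compact open vertex stabilisers.*

This was known for compactly presented groups [C], and for compactly generated groups whose compact open subgroups have bounded Haar measure [CMW]. The general case is recorded as open in [CMN, Remark 5.7].

### The main theorem

Let $E$ be a $G$-set. Two subsets of $E$ are *almost equal* if their symmetric difference is finite. A *$G$-cube* over $E$ is a $G$-invariant almost equality class $V$ of subsets of $E$, with the metric $|u\triangle v|$. A subgroup is *bounded* if its orbits in $V$ are bounded. The cube is *centred* if the stabiliser $G_w$ is bounded for every $w\in E$.

**Theorem D.** *Let $V$ be a centred $G$-cube over $E$. There is a $G$-tree $T$ such that a subgroup of $G$ fixes a vertex of $T$ if and only if it is bounded. Given $v\in V$, one can arrange that $G_v$ is a vertex stabiliser and that every edge stabiliser has a finite orbit in $E$.*

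The Almost Stability Theorem [DD, III.8.5] treats the case where every $G_w$ is finite. In that case it gives a tree with vertex set $V$ itself, which we do not assert in general.

Taking $E$ to be a set of half-spaces gives a geometric form of Theorem D. *If $G$ acts on any CAT(0) cube complex and every hyperplane stabiliser has bounded orbits, then the subgroups with bounded orbits are exactly the elliptic subgroups of some $G$-tree.* The action of $\mathbb Z^2$ on the plane shows that the hypothesis on stabilisers cannot be dropped.

The main new argument is in §4. We assign a height to each edge of $V$, and to each cut we assign a level, the least height of an edge that it cuts. A downward induction on the level reduces the problem to walls that cross only finitely many others, where classical structure trees apply (§3). In §5 we remove the finiteness assumption made in §4, and in §6 we deduce Theorems A–C.

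## 2. Preliminaries

Groups act on trees without inversions. A subgroup is *elliptic* if it fixes a vertex, or equivalently if it has a bounded orbit in the tree. We regard a cube $V$ as a connected graph: $u$ and $v$ span an edge of *direction* $w$ if $u\triangle v=\{w\}$.

The following fact is well known.

**Lemma 2.1.** *A bounded subgroup fixes a point of $V$.*

*Proof.* Take $v\in V$. The subgroup acts isometrically, with a bounded orbit, on the affine Hilbert space $1_v+\ell^2(E)$. It fixes the circumcentre $f$ of this orbit, and hence fixes $\{w:f(w)>1/2\}\in V$. ∎

For a centred cube we can therefore fix a $G$-map $E\to V$, written $w\mapsto x_w$. A centred $G$-cube is also centred for every subgroup of $G$.

Let $L\le G$. We use three definitions throughout.

- An $L$-tree is *admissible* if its edge stabilisers are bounded and every bounded subgroup of $L$ is elliptic.
- A *model* for $L$ is an admissible $L$-tree with bounded vertex stabilisers.
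- The *rank* of $L$ is the least cardinality of a set of subgroups, each cyclic or bounded, that generates $L$.

**Lemma 2.2.** *If $G$ has a model, then Theorem D holds for $G$.*

*Proof.* Let $t$ be a vertex of a model fixed by $G_v$. Attach a new orbit of leaves $Gt'\cong G/G_v$, joining $gt'$ to $gt$. By Lemma 2.1 there is a $G$-map $\sigma$ from the vertices of this tree to $V$, with $\sigma(t')=v$. Collapse every edge whose endpoints have the same image.

The map $\sigma$ descends, so the result is a model, and the image of $t'$ has stabiliser $G_v$. An edge stabiliser fixes two distinct points $p,q\in V$, so it preserves the finite non-empty set $p\triangle q$. ∎

**Blowing up.** This construction is standard. Let $S$ be an admissible $L$-tree. For one vertex $s$ in each orbit, let $T_s$ be an admissible $L_s$-tree. Replace the orbit of $s$ by $L\times_{L_s}T_s$, and reattach the edges of $S$ equivariantly at vertices fixed by their stabilisers. Such vertices exist because these stabilisers are bounded. The result is an admissible $L$-tree containing each $T_s$, and the vertices of $T_s$ keep their stabilisers.

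**Generating sets.** Let $L$ act on a graph, let $\Phi$ be a non-empty connected subgraph, and put
$$L^\Phi=\{g\in L:g\Phi\cap\Phi\neq\emptyset\}.$$
The component of $L\Phi$ containing $\Phi$ is $\langle L^\Phi\rangle\Phi$, and its stabiliser is $\langle L^\Phi\rangle$. This group is generated by the stabilisers of the vertices of $\Phi$, together with at most one element for each pair of vertices of $\Phi$.

Suppose that $L$ has finite rank, the graph is connected, and bounded subgroups of $L$ fix vertices. Then $L=\langle L^\Phi\rangle$ for some finite connected $\Phi$ through any prescribed vertex $p$. Indeed, include $gp$ for each cyclic generating subgroup $\langle g\rangle$, and a fixed vertex for each bounded one. In particular, $L\Phi$ is then connected.

**Discrete subsets.** Let $A$ be a subset of a $G$-set, with complement $A^*$ and stabiliser $G_A$. It *separates* $u$ and $v$ if it contains exactly one of them. It *cuts* an edge if it separates the endpoints. Let $d_A(u,v)$ be the number of distinct translates of $A$ that separate $u$ and $v$. Call $A$ *discrete* if $d_A$ is always finite.

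For an invariant pseudometric $d$, a subgroup is *$d$-bounded* if its orbits are bounded for $d$. The unqualified word "bounded" always refers to $V$.

**Lemma 2.3.** *Let $A,A_1,\dots,A_n$ be discrete, with each $G_{A_i}$ commensurable with $G_A$. Suppose that any two points separated by $A$ are separated by some $A_i$. Then $d_A\le c\sum_i d_{A_i}$ for some constant $c$.*

*Proof.* The elements $g$ for which $gA_i$ separates $u$ and $v$ form $d_{A_i}(u,v)$ left cosets of $G_{A_i}$. Each such coset is covered by $[G_{A_i}:G_{A_i}\cap G_A]$ left cosets of $G_A$. ∎

## 3. Walls with finitely many crossings

Two subsets $A,B$ are *nested* if one of $A\cap B$, $A\cap B^*$, $A^*\cap B$, $A^*\cap B^*$ is empty. Otherwise they *cross*. A *wall* is a partition of a set into two non-empty sides. We use the following classical result.

**Structure tree theorem** ([DD, II.2.20 and II.1.5]; for (ii) see [TW, Proposition 4.1], and for the tree see also [Di, §4]). *Let $K$ act on a connected graph $\Gamma$, and let $n\ge1$. There is a $K$-invariant set $\mathcal N$ of pairwise nested, non-empty proper sets of vertices, closed under complements, such that:*

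(i) *each member of $\mathcal N$ cuts at most $n$ edges;*

(ii) *each edge is cut by only finitely many members of $\mathcal N$;*

(iii) *every set of vertices cutting at most $n$ edges lies in the Boolean algebra generated by $\mathcal N$.*

*There is also a $K$-tree $T$ with edge set $\mathcal N$, and a $K$-map $\nu$ from the vertices of $\Gamma$ to those of $T$, such that $d_T(\nu p,\nu q)$ is the number $d_{\mathcal N}(p,q)$ of members of $\mathcal N$ separating $p$ and $q$.*

The next proposition is essentially known; compare [N] and [HT].

**Proposition 3.1.** *Let $K$ act on a non-empty set $Y$, preserving a set of walls with finitely many orbits. Suppose that the number $d(u,v)$ of walls separating $u$ and $v$ is always finite, and that each wall crosses only finitely many others. Then there is a $K$-tree whose elliptic subgroups are exactly the $d$-bounded subgroups, and whose edge stabilisers are commensurable with wall stabilisers.*

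*Proof.* Let $\Gamma$ be the 1-skeleton of Sageev's dual cube complex [Sa, Ni]. A vertex is a choice of one side of each wall, such that the chosen sides intersect pairwise and all but finitely many contain a given point of $Y$. The graph $\Gamma$ is connected, and its metric $d_\Gamma$ counts the walls on which two choices differ. The natural map $Y\to\Gamma$ pulls $d_\Gamma$ back to $d$.

Consider an edge whose endpoints differ on the wall $h$. For any other wall not crossing $h$, the choice at these endpoints is forced, because only one of its sides meets both sides of $h$. So only finitely many edges are dual to $h$. Hence $\Gamma$ has finitely many orbits of edges, and each edge stabiliser is commensurable with the stabiliser of the dual wall.

Apply the structure tree theorem, with $n$ at least the number of edges dual to any wall. By (i) and (ii), if $N\in\mathcal N$ cuts the edge $e$, then $K_N$ is commensurable with $K_e$. This gives the assertion about edge stabilisers. It remains to compare $d_{\mathcal N}$ with $d_\Gamma$. By (ii), $d_{\mathcal N}\le c\,d_\Gamma$ for some $c$.

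For the reverse inequality, let $A$ be the set of vertices choosing a given side of a given wall. Since $\mathcal N$ is nested, the $\mathbb F_2$-span of $1$ and the functions $1_N$ is closed under multiplication. Write $\delta$ for the set of edges cut. By (iii),
$$\delta A=\delta N_1+\dots+\delta N_r \pmod 2$$
for some $N_i\in\mathcal N$.

Restrict this equation to the edges whose stabilisers are commensurable with $K_A$. This leaves the left side unchanged and deletes exactly those terms for which $K_{N_i}$ is not commensurable with $K_A$. Counting along a path, any two vertices separated by $A$ are separated by one of the remaining $N_i$. Lemma 2.3, applied to each of the finitely many orbits of walls, gives $d_\Gamma\le c'd_{\mathcal N}$. ∎

## 4. Groups of finite rank

**Theorem 4.1.** *If $V$ is a centred $G$-cube and $G$ has finite rank, then $G$ has a model.*

Fix a finite connected subgraph $\Phi$ of $V$ such that $G\Phi$ is connected.

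### Heights, levels and corners

Every edge of $V$ can be written uniquely as
$$(w,S)=\{\,x_w\triangle S,\ x_w\triangle S\triangle\{w\}\,\},$$
where $w\in E$ and $S\subseteq E\setminus\{w\}$ is finite. Its *height* is $|S|$. Height is $G$-invariant.

A *cut* is a set $A\subseteq V$ for which there is a finite $F\subseteq E$ such that membership of $v$ in $A$ depends only on $v\cap F$. The *level* of $A$ is the least height of an edge cut by $A$. The *trivial* cuts $\emptyset$ and $V$ have level $\infty$. The cuts of level at least $j$ form a Boolean algebra.

For a non-trivial cut $A$, let $\Delta A$ be the set of edges of least height cut by $A$, and let $\partial A$ be the set of their endpoints. Note that $\partial A=\partial A^*$, and that this set meets both $A$ and $A^*$.

**Lemma 4.2.** *For a non-trivial cut $A$, the set $\Delta A$ is finite and $G_A$ is bounded. If $A$ is discrete, then $G_A$ is commensurable with $G_e$ for every $e\in\Delta A$.*

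*Proof.* Let $F$ be as in the definition of a cut. If $A$ cuts $(w,S)$, then $w\in F$ and $A$ also cuts $(w,S\cap F)$. So $(w,S)\in\Delta A$ implies $S\cup\{w\}\subseteq F$, and $\Delta A$ is finite.

The group $G_A$ permutes $\Delta A$. If $A$ is discrete, then $G_e$ permutes the finitely many translates of $A$ that cut $e$. The remaining assertions follow. ∎

A *system* is a family $\mathcal I=(A_i)$ of cuts, indexed by a $G$-set and satisfying $A_{gi}=gA_i$, such that
$$d_{\mathcal I}(u,v)=\#\{i:A_i\text{ separates }u,v\}$$
is always finite. Repetitions and trivial cuts are allowed. Every member of a system is discrete.

The next lemma is a form of Kropholler's corner argument [K].

**Lemma 4.3.** *Let $\mathcal I$ and $\mathcal J$ be systems of non-trivial cuts. Then the cuts $A\cap B$, indexed by the pairs $(A,B)\in\mathcal I\times\mathcal J$ with $\partial A\not\subseteq B$ and $\partial B\not\subseteq A$, form a system.*

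*Proof.* Fix $u,v\in V$. By symmetry it suffices to count the pairs with $u\in A\cap B$ and $v\notin A$. There are finitely many possibilities for $A$. For each of them, $B$ separates $u$ from a point of the finite set $\partial A$, which leaves finitely many possibilities for $B$. ∎

### The induction

We prove the following statement by downward induction on $j\ge 0$.

> **P(j).** For every system $\mathcal I$ of cuts of level at least $j$, there is an admissible $G$-tree whose vertex stabilisers are $d_{\mathcal I}$-bounded.

Theorem 4.1 is P(0) for the system $A_w=\{v:w\in v\}$, $w\in E$.

If $j$ exceeds the height of every edge of $\Phi$, then every cut of level at least $j$ is constant on $G\Phi$. So $G$ itself is $d_{\mathcal I}$-bounded, and the one-point tree proves P(j).

Now assume P(j+1), and let $\mathcal I$ be a system of cuts of level at least $j$.

**Step 1: reduction to irreducible cuts.** Only finitely many orbits of members of $\mathcal I$ cut an edge of $G\Phi$. On the vertices of $G\Phi$, therefore, $d_{\mathcal I}$ is a finite sum of multiples of pseudometrics $d_A$. So it suffices to treat finitely many non-trivial discrete cuts $A$. The translates of those of level greater than $j$ form a system $\mathcal U$.

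Call a discrete cut $A$ of level $j$ *reducible* if $A$ or $A^*$ is the disjoint union of two discrete cuts $A_1,A_2$ of level $j$ with $\Delta A=\Delta A_1\sqcup\Delta A_2$. In that case Lemmas 4.2 and 2.3 give $d_A\le c(d_{A_1}+d_{A_2})$. By induction on $|\Delta A|$, we may replace our cuts of level $j$ by finitely many irreducible ones.

Let $\mathcal W$ be the set of all translates of these irreducible cuts and of their complements. It is a system with finitely many orbits. We need an admissible tree whose vertex stabilisers are bounded for both $d_{\mathcal U}$ and $d_{\mathcal W}$.

**Step 2: corners of higher level.** We claim:

> (∗) Let $A\in\mathcal W$, and let $B$ be a non-trivial discrete cut. Suppose either that $B$ has level $j$ and $\partial B\cap A=\emptyset$, or that $B$ has level greater than $j$ and $\partial B\not\subseteq A$. Then $\partial A\subseteq B$ or $\partial A\subseteq B^*$. In the second case, $A\cap B$ has level greater than $j$.

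Under either hypothesis, $B$ cuts no edge of height $j$ that has an endpoint in $A$. So each edge of $\Delta A$ lies in $B$ or in $B^*$. The edges of height $j$ cut by $A\cap B$ are exactly the edges of $\Delta A$ lying in $B$, and likewise for $A\cap B^*$.

If both kinds of edge occurred, then $A\cap B$ and $A\cap B^*$ would both be discrete by Lemma 4.3, and $A$ would be reducible. This proves (∗).

Define two families of cuts:

- $\mathcal C$ is the set of non-empty cuts $A\cap B$, where $A,B\in\mathcal W$ and $\partial A\cap B=\partial B\cap A=\emptyset$.
- $\mathcal C'$ is the family of cuts $A\cap C$, indexed by the pairs $(A,C)$ such that $A\in\mathcal W$, one of $C,C^*$ lies in $\mathcal C$, $\partial A\cap C=\emptyset$, and $\partial C\not\subseteq A$.

Apply Lemma 4.3 and (∗), first to $\mathcal C$ and then to $\mathcal C'$. Both are systems of cuts of level greater than $j$.

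Put $\theta(v)=\{C\in\mathcal C:v\in C\}$. Then $\theta$ is a $G$-map from $V$ to a $G$-cube over $\mathcal C$. Moreover,
$$\theta\text{ is constant on }\partial A\text{ for every }A\in\mathcal W. \tag{1}$$
Indeed, given $C\in\mathcal C$, one of $A,A^*$ does not contain $\partial C$, and (∗) applies to it.

By P(j+1), there is an admissible tree $T'$ whose vertex stabilisers are bounded for $d_{\mathcal U}$, $d_{\mathcal C}$ and $d_{\mathcal C'}$. Let $K$ be one of these stabilisers. By Lemma 2.1, $K$ fixes a point $y$ of the cube over $\mathcal C$. Put
$$Y=\theta^{-1}(y),\qquad \mathcal W_1=\{A\in\mathcal W:\partial A\subseteq Y\},\qquad \mathcal W_0=\mathcal W\setminus\mathcal W_1.$$
The set $Y$ may be empty. Write $d_{\mathcal W}=d_0+d_1$, where $d_i$ counts the separating members of $\mathcal W_i$. Both $d_i$ are $G_y$-invariant pseudometrics on $V$.

**Step 3: $K$ is $d_0$-bounded.** For $u\in V$, let $R(u)$ be the union of the sets $\partial C$ with $C\in\theta(u)\triangle y$. This set is finite, and $R(ku)=kR(u)$ for $k\in K$. Fix $u$, and let $m$ be the number of members of $\mathcal W$ that separate $u$ from some point of $R(u)$.

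Let $k\in K$, and suppose that $A\in\mathcal W_0$ separates $u$ and $ku$. With at most $2m$ exceptions, $A$ separates neither $u$ from a point of $R(u)$ nor $ku$ from a point of $R(ku)$. Consider a non-exceptional $A$.

Take $z\in\partial A$. By (1) and the definition of $\mathcal W_0$, we have $\theta(z)\ne y$. Make the following choices in order:

- choose $C_0\in\theta(z)\triangle y$;
- let $C\in\{C_0,C_0^*\}$ be the side disjoint from $\partial A$;
- choose $A'\in\{A,A^*\}$ with $\partial C\not\subseteq A'$;
- let $u'$ be the member of $\{u,ku\}$ that lies in $A'$.

The cut $A$ separates $u'$ from a point of $\partial C_0$. Since $A$ is not exceptional, $C_0\notin\theta(u')\triangle y$. Hence $C_0$ separates $u'$ from $z$, so $u'\in C$. Thus $(A',C)$ indexes a member of $\mathcal C'$ that separates $u$ and $ku$. It follows that
$$d_0(u,ku)\le 2m+2d_{\mathcal C'}(u,ku),$$
and the right side is bounded independently of $k$.

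**Step 4: a tree for $d_1$.** We find an admissible $K$-tree whose vertex stabilisers are $d_1$-bounded. If $\mathcal W_1$ is empty, take a point. So assume that it is non-empty.

The group $G_y$ acts on $Y$. If $A$ and $gA$ both lie in $\mathcal W_1$, then $gy=y$. So $\mathcal W_1$ has finitely many $G_y$-orbits. Each $A\in\mathcal W_1$ induces a wall on $Y$, because $\partial A\subseteq Y$.

Let $A,B\in\mathcal W_1$, and suppose that $B$ separates no two points of $\partial A$. Their walls on $Y$ are then distinct. We show that these walls do not cross.

Replacing $B$ by $B^*$ if necessary, assume that $\partial A\cap B=\emptyset$. By (∗), with the roles of $A$ and $B$ exchanged, $\partial B$ lies on one side of $A$. Replacing $A$ by $A^*$ if necessary, assume that $\partial B\cap A=\emptyset$. Now $A\cap B$ is empty or belongs to $\mathcal C$, so it is constant on $Y$. It misses $\partial A\subseteq Y$, and therefore it misses $Y$, as required.

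For each $A$, only finitely many $B$ separate two points of $\partial A$. So each wall on $Y$ crosses only finitely many others, and is induced by only finitely many members of $\mathcal W_1$. There are finitely many orbits, so the wall pseudometric on $Y$ is bi-Lipschitz equivalent to $d_1$. By Lemma 4.2, wall stabilisers are bounded.

Proposition 3.1 gives a $G_y$-tree with bounded edge stabilisers whose elliptic subgroups are the $d_1$-bounded ones. A bounded subgroup of $G_y$ fixes a point of $V$, so it is $d_1$-bounded. The tree is therefore admissible. Restrict the action to $K$.

**Conclusion.** Blow up $T'$ using the trees of Step 4. The resulting tree is admissible, and by Steps 3 and 4 its vertex stabilisers are bounded for $d_{\mathcal U}$ and $d_{\mathcal W}$. This proves P(j), and hence Theorem 4.1. ∎

## 5. Groups of arbitrary rank

We prove that models exist by induction on the rank. Let $G$ have infinite rank $\kappa$. Assume that Theorem D holds for every group and centred cube for which the rank is less than $\kappa$. Call a subgroup of $G$ *small* if its rank is less than $\kappa$.

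The strategy follows Swan [Sw] and Dicks–Dunwoody [DD, Chapter III]. In particular, the disjointness condition in Lemma 5.1(b) is modelled on theirs.

### Factors

For $M\le L\le G$, call $M$ a *factor* of $L$ if it is the stabiliser of a vertex in an admissible $L$-tree. Blowing up gives two facts.

- **(F1)** A factor of a factor of $L$ is a factor of $L$.
- **(F2)** Suppose that $M$ is a factor of $L$ and that $L$ has a model. Then every model $T_M$ for $M$ is an $M$-subtree of a model for $L$ in which $L_t=M_t$ for all vertices $t$ of $T_M$.

For (F2), use $T_M$ at the vertex with stabiliser $M$, and restrictions of a model for $L$ at the other orbits of vertices.

A *subcube* with direction set $D\subseteq E$ is a set $Z=\{v\in V:v\triangle z\subseteq D\}$, where $z\in V$. We regard it as a connected subgraph. Its *projection* is
$$\pi_Z(v)=z\triangle\big((v\triangle z)\cap D\big),$$
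which does not depend on the choice of $z\in Z$.

Fix $o\in V$. For $M\le G$, put
$$E(M)=\bigcup_{g\in M}(o\triangle go).$$
This set is $M$-invariant. If $D$ is $M$-invariant, then $\{g\in M:o\triangle go\subseteq D\}$ is a subgroup. Hence $E(M)=M\cdot\bigcup_iE(M_i)$ whenever the subgroups $M_i$ generate $M$. If $M$ has finite rank, then $E(M)$ has finitely many $M$-orbits, because $M\Phi$ is connected for some finite subgraph $\Phi$ containing $o$.

**Lemma 5.1.** *Let $L$ be small.*

(a) *If $D\subseteq E$ is $L$-invariant, then $\{g\in L:o\triangle go\subseteq D\}$ is a factor of $L$.*

(b) *If $M\le L$ and $gE(M)\cap E(M)=\emptyset$ for all $g\in L\setminus M$, then $M$ is a factor of $L$.*

*Proof.* Suppose that $V'$ is an $L$-cube over a set $E'$ whose point stabilisers are bounded in $V$, and that there is an $L$-map $V\to V'$. Subgroups bounded in $V$ are then bounded in $V'$. So $V'$ is centred, and $L$ has rank less than $\kappa$ with respect to it. The tree that Theorem D gives for $V'$ is admissible for $V$, since its edge stabilisers have finite orbits in $E'$. Thus $L_{v'}$ is a factor of $L$ for every $v'\in V'$.

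For (a), take $E'=E\setminus D$, the map $v\mapsto v\setminus D$, and $v'=o\setminus D$.

For (b), let $Z$ be the subcube through $o$ with direction set $E(M)$. It is $M$-invariant. For $a=gM\in L/M$, put $Z_a=gZ$ and $\pi_a=\pi_{Z_a}$. These subcubes have pairwise disjoint direction sets. Define
$$E'=\{(a,p):a\in L/M,\ p\in Z_a\},\qquad \psi(v)=\{(a,\pi_av):a\in L/M\}.$$
Moving $v$ along an edge changes at most one $\pi_av$. So $\psi$ is an $L$-map into an $L$-cube $V'$ of the required kind.

For $a\ne M$, the map $\pi_a$ is constant on $Z$. Hence $M$ fixes $v'=\psi(o)\setminus\{(M,o)\}$. Since $M$ is the only coset that does not occur in $v'$, we have $L_{v'}=M$. ∎

**Lemma 5.2.** *Every subgroup $K$ of finite rank lies in a subgroup $M$ of finite rank that is a factor of every finite-rank subgroup containing $M$.*

*Proof.* Say that a subgroup $H$ *fills* a subgroup $J\ge H$ if $E(J)=J\cdot E(H)$. This relation is transitive. Let $\mathcal D$ be the set of finite-rank subgroups filled by $K$. It contains $K$ and is closed under finite joins, so $N=\bigcup\mathcal D$ is a subgroup.

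*Construction of $M$.* Write $E(K)=KF$ with $F$ finite. The group
$$P=\langle g\in N:gF\cap F\ne\emptyset\rangle$$
is generated by the bounded groups $N_w$, $w\in F$, and finitely many elements. So it has finite rank, and $E(P)=PF'$ for some finite $F'\subseteq E(N)$.

Choose $M_1\in\mathcal D$ with $F'\subseteq E(M_1)=M_1F$, and put $M=\langle P,M_1\rangle$. Then $E(M)=MF$, so $M\in\mathcal D$. If $g\in N$ and $gE(M)$ meets $E(M)$, then $g\in MPM=M$. By Lemma 5.1(b), $M$ is a factor of every member of $\mathcal D$ that contains it.

Now let $L\ge M$ have finite rank. By (F1), it suffices to find a finite-rank factor of $L$ that is filled by $M$.

*Construction of this factor.* Let $T$ be a model for $L$, and let $\sigma$ be an $L$-map from its vertices to $V$. Choose a finite subtree $\Sigma$ with $M=\langle M^\Sigma\rangle$. If $M\le J\le L$, then $\langle J^\Sigma\rangle$ contains $M$ and has finite rank. It is a factor of $J$, as one sees by collapsing the components of $J\Sigma$ in $T$.

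Starting from $L_0=L$, define
$$D_n=L_nE(M),\qquad J_n=\{g\in L_n:o\triangle go\subseteq D_n\},\qquad L_{n+1}=\langle J_n^\Sigma\rangle.$$
By Lemma 5.1(a) and (F1), each $L_n$ is a finite-rank factor of $L$ containing $M$.

Let $F''$ be the union of the sets $o\triangle\sigma(t)$ over the vertices $t$ of $\Sigma$. Since $F''$ is finite and the $D_n$ decrease, there is an $n$ with $F''\cap D_n=F''\cap D_{n+1}$.

Let $g\in J_n^\Sigma$. Then $gt=t'$ for some vertices $t,t'$ of $\Sigma$, so $o\triangle go\subseteq F''\cup gF''$. Also $o\triangle go\subseteq D_n$, and $g$ preserves both $D_n$ and $D_{n+1}$. Therefore
$$o\triangle go\subseteq (F''\cap D_n)\cup g(F''\cap D_n)\subseteq D_{n+1}.$$
These elements generate $L_{n+1}$, so $E(L_{n+1})=D_{n+1}$. Thus $M$ fills $L_{n+1}$. ∎

### Bounded subgroups in a union

A bounded subgroup of an increasing union of groups need not lie in any one of them. The next lemma deals with this difficulty.

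Call a subcube $Z$ *closed* if $x_w\in Z$ for every direction $w$ of $Z$. Every finite subset of $V$ lies in a countable closed subcube: start with a finite subcube through a point $z$, and repeatedly adjoin the directions in $x_w\triangle z$ for each direction $w$ already present.

**Lemma 5.3.** *Let $\mathcal Z$ be a non-empty $L$-invariant set of closed subcubes whose union is a connected graph, with vertex set $Y$. Then every bounded subgroup of $L$ has a finite orbit in $Y$.*

*Proof.* Let $I$ be the kernel of the augmentation $\mathbb Z[V]\to\mathbb Z$. It is spanned by the differences
$$[w,S]=(x_w\triangle S\triangle\{w\})-(x_w\triangle S)$$
along the edges $(w,S)$. Extend each $\pi_Z$ linearly. If $Z$ is closed with direction set $D$, then
$$\pi_Z[w,S]=\begin{cases}[w,S\cap D]&\text{if }w\in D,\\0&\text{otherwise.}\end{cases}$$
So the $\pi_Z$, for $Z\in\mathcal Z$, are commuting idempotents on $I$. Each element of $I$ lies in a subgroup preserved by all of them, on which they induce only finitely many distinct maps. Hence
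$$Q=\prod_{Z\in\mathcal Z}(1-\pi_Z)$$
is a well-defined $L$-endomorphism of $I$.

Expanding the product shows that $(1-Q)I\subseteq\mathbb Z[Y]$. Also $Q$ kills the difference of any two points of one $Z\in\mathcal Z$. By connectedness, it kills the difference of any two points of $Y$. For $v\in V$, the element
$$\rho(v)=v-Q(v-y)=y+(1-Q)(v-y)\in\mathbb Z[Y]$$
is therefore independent of $y\in Y$. It is fixed by $L_v$ and has augmentation $1$. Its support is a finite non-empty $L_v$-invariant subset of $Y$. ∎

### Proof of Theorem D

Let the cyclic or bounded subgroups $P_i$, $i<\kappa$, generate $G$. Choose countable closed subcubes $Z_i$ containing $o$, with $P_i\le\langle G^{Z_i}\rangle$. For $1\le\alpha\le\kappa$, put
$$\Phi_\alpha=\bigcup_{i<\alpha}Z_i,\qquad L_\alpha=\langle G^{\Phi_\alpha}\rangle.$$
This is an increasing chain of subgroups, continuous at limit ordinals, with $L_\kappa=G$. The rank of $L_\alpha$ is at most $\max\{|\alpha|,\aleph_0\}$, and $G_z\le L_\alpha$ for every vertex $z$ of $\Phi_\alpha$. Since $L_\alpha\Phi_\alpha$ is connected, Lemma 5.3 gives:

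> (†) If every $G_z$ with $z\in\Phi_\alpha$ is elliptic in an $L_\alpha$-tree, then so is every bounded subgroup of $L_\alpha$.

*Case $\kappa=\aleph_0$.* List the groups $P_i$ and the groups $G_z$, $z\in\Phi_\kappa$, as $H_1,H_2,\dots$. By Lemma 5.2, there are finite-rank subgroups $M_1\le M_2\le\cdots$ such that $H_n\le M_n$ and each $M_n$ is a factor of $M_{n+1}$.

By (F2), they have models $T_1\subseteq T_2\subseteq\cdots$ in which the stabiliser of a vertex never changes. The union is a $G$-tree with bounded vertex stabilisers. By (†), it is a model.

*Case $\kappa>\aleph_0$.* Each $L_\alpha$ with $\alpha<\kappa$ is small, so it has a model.

Every $w\in E(L_\alpha)$ is the direction of an edge of the connected graph $L_\alpha\Phi_\alpha$. This graph is a union of closed subcubes, so it contains $x_w$. If $w$ and $gw$ both lie in $E(L_\alpha)$, then $g$ therefore stabilises the component $L_\alpha\Phi_\alpha$ of $G\Phi_\alpha$, so $g\in L_\alpha$. By Lemma 5.1(b), $L_\alpha$ is a factor of $L_{\alpha+1}$.

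Construct models $T_\alpha$ recursively, using (F2) at successor ordinals and taking unions at limit ordinals. The stabiliser of a vertex never changes, so the vertex stabilisers of each union are bounded. At a limit $\lambda$, each $G_z$ with $z\in\Phi_\lambda$ lies in an earlier $L_\alpha$ and is elliptic. So $T_\lambda$ is a model by (†). In particular, $T_\kappa$ is a model for $G$.

In both cases Lemma 2.2 completes the induction. ∎

## 6. Proofs of Theorems A, B and C

The next argument adapts the deduction of the Stallings–Swan theorem from the Almost Stability Theorem; see [Di, §2].

**Proposition 6.1.** *Let $X$ be a non-empty $G$-set, let $R$ be a non-zero commutative ring, and let $I$ be the kernel of the augmentation $R[X]\to R$. Suppose that*
$$\beta\colon R[X\times X]\to I,\qquad \beta(a,b)=b-a,$$
*has an $RG$-linear section $s$. Then there is a $G$-tree whose elliptic subgroups are exactly the subgroups with a finite orbit in $X$.*

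*Proof.* For $e=(a,b)\in X\times X$, let $f_e(x)$ be the coefficient of $e$ in $s(x-a)$. Then $f_{ge}(gx)=f_e(x)$, and
$$\sum_e\big(f_e(x)-f_e(x')\big)e=s(x-x').$$
Put $E=(X\times X)\times R$ and $\psi(x)=\{(e,f_e(x)):e\in X\times X\}$. The sum above is finite, so $\psi$ is a $G$-map into a $G$-cube $V$ over $E$. The stabiliser of $((a,b),r)$ fixes $\psi(a)$, so $V$ is centred.

A subgroup with a finite orbit in $X$ is bounded. Conversely, suppose that $K$ fixes $v\in V$. The finite sum
$$\xi(x)=\sum_{(e,r)\in E}\big(1_{\psi(x)}(e,r)-1_v(e,r)\big)\,re$$
defines a $K$-map $X\to R[X\times X]$ with $\xi(x)-\xi(x')=s(x-x')$. So $x-\beta\xi(x)$ is independent of $x$. It is fixed by $K$ and has augmentation $1$. Its support is a finite non-empty $K$-invariant subset of $X$. Now apply Theorem D. ∎

### Proof of Theorem A

We use the following theorem of Grant, Meir and Patchkoria [GMP]: *if $Q$ is a finite group and $\mathcal G$ is a family of proper subgroups of $Q$, then $\operatorname{cd}_{\mathcal G}Q\ge2$.*

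For a $G$-set $S$, write $\mathbb Z[S^?]$ for the Bredon module $G/H\mapsto\mathbb Z[S^H]$. The free Bredon modules are those for which $S$ has stabilisers in $\mathcal F$ [F, Chapter 1].

Since $\operatorname{cd}_{\mathcal F}G\le\operatorname{gd}_{\mathcal F}G$, only one implication needs proof. Suppose that $\operatorname{cd}_{\mathcal F}G\le1$, and put $X=\coprod_{H\in\mathcal F}G/H$. The kernel of the epimorphism $\mathbb Z[X^?]\to\underline{\mathbb Z}$ is projective. So the map $(a,b)\mapsto b-a$ from $\mathbb Z[(X\times X)^?]$ onto this kernel splits.

Evaluating at $G/1$ gives the hypothesis of Proposition 6.1. We obtain a $G$-tree $T$ whose elliptic subgroups are exactly those with a finite-index subgroup in $\mathcal F$.

Let $K$ be elliptic, and choose $N\in\mathcal F$ normal and of finite index in $K$. Put
$$Q=K/N,\qquad \mathcal G=\{H/N:N\le H\le K,\ H\in\mathcal F\}.$$
Restrict Bredon modules along the functor $Q/(H/N)\mapsto G/H$. This operation is exact and preserves the constant module. It sends a free module $\mathbb Z[S^?]$ to the free module on the $Q$-set $S^N$, so it preserves projectives. Hence $\operatorname{cd}_{\mathcal G}Q\le1$. By the quoted theorem, $Q\in\mathcal G$, which means that $K\in\mathcal F$.

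Thus $T^H$ is a non-empty subtree for $H\in\mathcal F$, and is empty otherwise. So $T$ is a model for $E_{\mathcal F}G$. ∎

In particular, this answers Fluch's question and removes the countability hypothesis from Degrijse's theorem.

**Corollary 6.2.** *A group has Bredon cohomological dimension at most one for the family of virtually cyclic subgroups if and only if it is countable and locally virtually cyclic.*

*Proof.* Sufficiency is in [F, Chapter 6]. Conversely, Theorem A gives a tree with virtually cyclic vertex stabilisers in which every element is elliptic. Such an action fixes a vertex or an end [DD, I.4.12]. In the second case, the group is the increasing union of the pointwise stabilisers of the tails of a ray. In both cases it is countable and locally virtually cyclic. ∎

### Proof of Theorem B

Since $AH=A$, we may regard $A$ as a subset of $X=G/H$. Let $\mathcal P$ be the partition of $X$ in which two points share a block if no $hA$, $h\in H$, separates them. It is $H$-invariant, so $\mathcal P_c=g\mathcal P$ is well defined for $c=gH\in X$.

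The set $gA$ separates $aH$ and $bH$ exactly when $g^{-1}\in Aa^{-1}\triangle Ab^{-1}$. Such elements $g$ lie in finitely many cosets $gH$. So any two points of $X$ share a block of $\mathcal P_c$ for all but finitely many $c$. Put
$$E=X\sqcup\{(c,P):c\in X,\ P\in\mathcal P_c\},\qquad \psi(x)=\{x\}\cup\{(c,P):x\in P\in\mathcal P_c\}.$$
Then $\psi$ is an injective $G$-map into a $G$-cube $V$ over $E$. The stabiliser of any element of $E$ fixes a point of $X$. So it is conjugate into $H$, and $V$ is centred.

Suppose that $G$ fixes some $v\in V$, and let $x_0=H\in X$. For all but finitely many $c$, there is exactly one $P$ with $(c,P)\in v$, and this $P$ contains $x_0$. By invariance and transitivity, there is a block $P_0\in\mathcal P$ such that, for every $g$, the only block paired with $gH$ in $v$ is $gP_0$.

Hence $g^{-1}x_0\in P_0$ for all $g$ outside finitely many cosets $gH$. Equivalently, the preimage of $X\setminus P_0$ in $G$ is $H$-finite. But $P_0$ lies in $A$ or in its complement, and this contradicts properness. So $G$ is not bounded.

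Theorem D, applied with $v=\psi(x_0)$, gives the required tree. If $G$ is generated by $H$ and finitely many elements, this tree has an invariant subtree with finitely many orbits of edges. Pass to a minimal invariant subtree and collapse all but one orbit of edges. Bass–Serre theory gives the splitting. ∎

### Proof of Theorem C

Rational discrete cohomological dimension is the projective dimension of $\mathbb Q$ in the category of $\mathbb QG$-modules with open point stabilisers. In this category, $\mathbb Q[G/U]$ is projective for every compact open subgroup $U$ [CW]. The chain complex of a tree with compact open vertex stabilisers is therefore a projective resolution of length at most one.

Conversely, suppose that the dimension is at most one. Choose a compact open subgroup $U$, and put $X=G/U$. The augmentation kernel of $\mathbb Q[X]$ is projective, so Proposition 6.1 applies.

In the resulting tree, choose a vertex $t$ fixed by $U$, and pass to the subtree spanned by $Gt$. Every vertex of this subtree lies between two points of $Gt$. Its stabiliser therefore contains the intersection of two conjugates of $U$, so it is open, and hence closed. It also has a finite orbit in $G/U$, so it is compact. ∎
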